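\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator*{\osc}{osc}
\begin{document}

\title{\bf Self-similar versus stable type II blow-up for the supercritical parabolic Hardy equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how typical nonnegative solutions to
$$
\partial_tu=\Delta u+|x|^{\sigma}u^p, \quad x\in\real^N,
$$
blow up, when $N\geq3$, $\sigma\in(-2,0)$ and $p>(N+2\sigma+2)/(N-2)$. The answer changes at an explicit exponent $p_*$, which for large $N$ is the Lepin-type exponent $\overline{p_L}(\sigma)$ of Iagar, Mu\~noz and S\'anchez.

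For $p<p_*$, blow-up is of \emph{type I for almost every datum} in ordered families, with no symmetry assumption. Among radially nonincreasing data, an open and dense set is attracted by one and the same self-similar profile.

For $p>p_*$, an open and dense set of radially nonincreasing data, which contains the positive constants, leads to \emph{type II} blow-up with one explicit rate. For $\sigma\leq-1$ this behavior persists under all small perturbations, radial or not. Hence, for $\sigma\in(-2,-1]$ and $p\neq p_*$, \emph{type II blow-up occurs on a nonempty open set of data if and only if $p>p_*$}.
\end{abstract}

\section{Introduction}

Blow-up of a nonnegative solution to
\begin{equation}\label{eq.hom}
\partial_tu=\Delta u+u^p
\end{equation}
is of type I if the solution grows no faster than the solution of $u'=u^p$ with the same blow-up time, and of type II otherwise. Below the Sobolev exponent only type I occurs \cite{GK87}. Above it, two more mechanisms appear. Radial self-similar solutions with a non-constant profile exist below the \emph{Lepin exponent} and not above it \cite{Le90, Mi09, PQ20}, and type II solutions have been built in \cite{HV94, Co17, dPMWZ}, among other works. At least in the radial class, both mechanisms are exceptional: Matano and Merle \cite{MM11} showed that generic blow-up is of type I with a constant profile. In the same spirit, a self-similar solution which increases in time and has a bounded profile does not depend on $x$ \cite{WWW, CH}.

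\medskip

\noindent\textbf{The Hardy equation.} This paper deals with
\begin{equation}\label{eq1}
\partial_tu=\Delta u+|x|^{\sigma}u^p, \qquad u(\cdot,0)=u_0\in L^\infty(\real^N), \quad u_0\geq0,
\end{equation}
always in the range
\begin{equation}\label{range}
N\geq3, \qquad -2<\sigma<0, \qquad p>p_S(\sigma):=\frac{N+2\sigma+2}{N-2}.
\end{equation}
Set
$$
m=\frac{\sigma+2}{p-1}, \quad \alpha=\frac m2, \quad A=N-2-2m>0, \quad Z_0=m(N-2-m), \quad B=(p-1)Z_0.
$$
The equation has the singular steady state $U(x)=Z_0^{1/(p-1)}|x|^{-m}$ and a positive radial steady state $Q$ with $Q(0)=1$. It has no nonzero solution independent of $x$, so the generic pattern of \eqref{eq.hom} is not available at the origin. The natural substitutes are the solutions $(T-t)^{-\alpha}f(|x|/\sqrt{T-t})$, where
\begin{equation}\label{SSODE}
f''+\Big(\frac{N-1}{\xi}-\frac\xi2\Big)f'-\alpha f+\xi^\sigma f^p=0, \quad \xi>0.
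\end{equation}
Filippas and Tertikas \cite{FT00} found infinitely many profiles when $p<p_{JL}(\sigma)$. Here $p_{JL}(\sigma)$ is the Joseph-Lundgren exponent: $p\geq p_{JL}(\sigma)$ means $A^2\geq4B$, which is possible only if $N>10+4\sigma$. For $N\geq2(2-\sigma)/(\sigma+2)$, Iagar, Mu\~noz and S\'anchez \cite{IMS} obtained a decreasing profile up to a new exponent,
$$
\overline{p_L}(\sigma)=\frac{\sigma(N-2+\sigma)}{\sigma(N-2)+4} \ \text{ if } \sigma(N-2)+4<0, \qquad \overline{p_L}(\sigma)=\infty \ \text{ otherwise},
$$
and gave numerical evidence that there is none beyond it. For $p>p_{JL}(\sigma)$, particular radial type II solutions were constructed by Mukai and Seki \cite{MS21}, along the lines of \cite{HV94}.

These results provide a list of possible singularities. Our purpose is to decide which of them are observed when the datum is not specially prepared.

\medskip

\noindent\textbf{Main results.} Define
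\begin{equation}\label{pstar}
p_*:=\begin{cases}\overline{p_L}(\sigma), & \text{if } N\geq\frac{2(2-\sigma)}{\sigma+2},\\[1mm] p_{JL}(\sigma), & \text{otherwise},\end{cases}
\qquad \gamma:=\frac{A-\sqrt{A^2-4B}}{2} \quad (p\geq p_{JL}(\sigma)).
\end{equation}
We shall see that $\gamma<2$ for $p>p_*$. Let $T=T(u_0)$ be the maximal existence time. If $T<\infty$, we say that blow-up is of \emph{type I} when
\begin{equation}\label{typeI}
\|u(t)\|_\infty\leq C(T-t)^{-1/(p-1)}, \qquad \sup_{|x|\leq R\sqrt{T-t}}u(x,t)\leq C_R(T-t)^{-\alpha} \ \text{ for all } R>0,
\end{equation}
and of \emph{type II} otherwise. These are the rates dictated by scaling away from the origin and at the origin, respectively. Let $\cR$ be the class of bounded, nonnegative, radially symmetric and nonincreasing functions. For data in $\cR$, \eqref{typeI} simply reads $\|u(t)\|_\infty\leq C(T-t)^{-\alpha}$.

A function $\varphi$ is an \emph{admissible direction} at $u_0$ if $u_0\leq C\varphi$ and $c\leq(1+|x|)^{k}\varphi\leq C$ for some $k\geq0$ and $c,C>0$. The choice $\varphi\equiv1$ is always allowed. We call $u_0$ \emph{typical} if $T(u_0)<\infty$ and, for some admissible $\varphi$,
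\begin{equation}\label{typical}
T(u_0+\lambda\varphi)\geq T(u_0)-C\lambda \quad\text{for all small }\lambda>0.
\end{equation}
It is \emph{typical in $\cR$} if in addition $u_0,\varphi\in\cR$. The function $\lambda\mapsto T(u_0+\lambda\varphi)$ is monotone, so Lebesgue's differentiability theorem justifies the name:
\begin{quote}
\emph{for every $u_0$ and every admissible $\varphi$, the datum $u_0+\lambda\varphi$ is typical for almost every $\lambda>0$ for which the solution blows up.}
\end{quote}
Positive constants lead to blow-up (Lemma \ref{lem.radial}(a)). Thus typical data are dense, in the $L^\infty$ norm, among nonnegative data, and data which are typical in $\cR$ are dense in $\cR$. By scaling $T(\lambda)=\lambda^{-1/\alpha}T(1)$, so every positive constant is typical in $\cR$.

Our first result shows that above $p_*$ the picture known for \eqref{eq.hom} is reversed.

\begin{theorem}\label{th.II}
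Let $p>p_*$ and let $u_0$ be typical in $\cR$. Then $u$ stays bounded outside every neighborhood of the origin, and there is $a>0$ such that, with $L(t)=a(T-t)^{1/\gamma}$ and as $t\to T$,
\begin{equation}\label{behII}
\begin{split}
&L(t)^m\,u(L(t)y,t)\to Q(y) \quad\text{uniformly in }\real^N,\\
&(T-t)^{\alpha}u(y\sqrt{T-t},t)\to U(y) \quad\text{locally uniformly in }\real^N\setminus\{0\}.
\end{split}
\end{equation}
In particular $\|u(t)\|_\infty\sim a^{-m}(T-t)^{-m/\gamma}$, and blow-up is of type II. Moreover:

(a) The same conclusions hold, with their own $T$ and $a$, for all radial data $v_0\geq0$ with $\|v_0-u_0\|_\infty$ small.

(b) If $B<N-1$, which is always true for $\sigma\leq-1$, they hold for all data $v_0\geq0$ with $\|v_0-u_0\|_\infty$ small, without any symmetry.

(c) If $B>N-1$, they fail for some data arbitrarily close to $u_0$.
\end{theorem}

For instance, for $\partial_tu=\Delta u+u^2/|x|$ in $\real^{10}$, every datum uniformly close to $1$ blows up at the rate $(T-t)^{-(3+\sqrt2)/7}$, while the self-similar rate is $(T-t)^{-1/2}$. For $\sigma<-7/4$, stable type II blow-up occurs already in dimension three. We are not aware of any earlier open set of data with type II blow-up for \eqref{eq1} or \eqref{eq.hom}. The next theorem shows that there is no such set below $p_*$, even where type II solutions are known to exist.

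\begin{theorem}\label{th.I}
Let $p<p_*$. Every typical datum, symmetric or not, leads to type I blow-up. In particular, the set of data leading to type II blow-up has empty interior, and it meets each half-line $\{u_0+\lambda\varphi:\lambda>0\}$, with $\varphi$ admissible, in a set of measure zero.
\end{theorem}

In the class $\cR$ we also identify the profile. Although \eqref{SSODE} may have infinitely many bounded positive solutions, the evolution selects only one.

\begin{theorem}\label{th.prof}
Let $p<p_*$. There is exactly one positive, bounded, nonincreasing solution $f_*$ to \eqref{SSODE} such that $\xi^mf_*(\xi)$ is nondecreasing. It satisfies $f_*/U\to K_*\in(1,\infty)$ at infinity. If $u_0$ is typical in $\cR$, then
\begin{equation}\label{behI}
\lim_{t\to T}\,\sup_{y\in\real^N}\big|(T-t)^{\alpha}u(y\sqrt{T-t},t)-f_*(|y|)\big|=0, \qquad \lim_{x\to0}\frac{u(x,T)}{U(x)}=K_*.
\end{equation}
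The same holds for all $v_0\in\cR$ with $\|v_0-u_0\|_\infty$ small.
\end{theorem}

The profile built in \cite[Section 4]{IMS} has the two monotonicity properties above, so it coincides with $f_*$. Its uniqueness and its role in the dynamics are the new points here.

\medskip

\noindent\textbf{Discussion.} A similar transition is expected for the corotational harmonic map heat flow. There, generic self-similar blow-up is seen numerically in dimensions three to six \cite{BB11}, while in higher dimensions self-similar profiles disappear \cite{BW15} and there are type II solutions which are stable within the symmetry class \cite{GIN}. Stability of a self-similar profile for a different inhomogeneous heat equation is proved in \cite{GKS}.

The use of ordered families to reach generic statements goes back to \cite{MM11}, and to \cite{FRS, CCMS} in other contexts. We also use the energy of Giga and Kohn \cite{GK85, GK87}, a small energy criterion in the style of \cite{CDZ}, and the subsolution $u^p$ of Friedman and McLeod \cite{FM85}.

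Some questions remain open. At $p=p_*$, Lemmas \ref{lem.radial} and \ref{lem.noprof} show that every blow-up in $\cR$ is of type II, but we do not find the rate or study stability. We do not treat the case $B=N-1$, nor non-radial perturbations of $f_*$.

\medskip

\noindent\textbf{Structure of the paper.} Section \ref{sec.prep} collects estimates valid in the whole range \eqref{range}. Section \ref{sec.II} opens with the calculation that produces $p_*$ and then proves Theorem \ref{th.II}. Theorems \ref{th.I} and \ref{th.prof} are proved in Section \ref{sec.I}.

\section{Self-similar variables and a priori estimates}\label{sec.prep}

Throughout, $\tau=T-t$, $B_r$ is the ball of radius $r$ centered at the origin, and \emph{rescaling} means replacing $u$ by the solution $r^mu(rx,r^2t)$.

\subsection{Basic facts}\label{subsec.basic}

Since $\|e^{t\Delta}(|x|^\sigma h)\|_\infty\leq Ct^{\sigma/2}\|h\|_\infty$, the usual local theory in $L^\infty$ applies to \eqref{eq1}, see \cite{BSTW17, QS}. It gives a unique maximal solution, the comparison principle, $C^1$ dependence on the datum, lower semicontinuity of $T$, invariance of $\cR$ and, if $T<\infty$,
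\begin{equation}\label{lower}
\|u(t)\|_\infty\geq c\,\tau^{-\alpha}.
\end{equation}
For $t>0$, a nonzero solution is positive, continuous, and smooth for $x\neq0$. On compact subintervals of $(0,T)$, the functions $u_t$ and $\min\{|x|,1\}\nabla u$ are bounded, and they depend continuously on $u_0$ in the uniform norm.

The function $u_t$ solves the linearized equation
\begin{equation}\label{lin}
\partial_t\zeta=\Delta\zeta+p|x|^\sigma u^{p-1}\zeta.
\end{equation}
As $|x|^\sigma\in L^q_{\rm loc}$ for some $q>N/2$, the comparison principle and the local boundedness and H\"older estimates of \cite[Chapter III]{LSU} apply to \eqref{lin}. A point has zero capacity, so for bounded sub- and supersolutions it is enough to check the inequality for $x\neq0$.

\begin{lemma}\label{lem.typ}
Let $u_0$ be typical, with direction $\varphi$. Let $u_\lambda$ be the solution with datum $u_0+\lambda\varphi$ and $\zeta_\lambda=\partial_\lambda u_\lambda$. Then $0<\zeta_0\leq\zeta_\lambda$ and $\lambda\zeta_0\leq u_\lambda$ while $u_\lambda$ exists, and there are $c_*,C>0$ such that
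\begin{equation}\label{typ}
T(u_0+c_*\tau\varphi)\geq T-\tau/2 \quad (0<\tau\leq T), \qquad |u_t|\leq C\zeta_0 \quad (T/2\leq t<T).
\end{equation}
\end{lemma}
\begin{proof}
The function $\zeta_\lambda$ solves the linearization at $u_\lambda$, with datum $\varphi$. The potential increases with $\lambda$, hence so does $\zeta_\lambda$, and integration in $\lambda$ gives $\lambda\zeta_0\leq u_\lambda$. The first part of \eqref{typ} is \eqref{typical}. Duhamel's formula gives $u\leq C(1+|x|)^{-k}$ for $t\leq T/2$, and interior estimates give the same bound for $|u_t|$ at $t=T/2$. Since $\zeta_0(T/2)\geq e^{(T/2)\Delta}\varphi\geq c(1+|x|)^{-k}$, the second part follows by comparison.
\end{proof}

\subsection{The energy}

Let $T<\infty$. For $0<t_0\leq T$ put
$$
w^{t_0}(y,s)=(t_0-t)^\alpha u(y\sqrt{t_0-t},t), \qquad s=-\ln(t_0-t).
$$
With $\cL=\Delta-\frac y2\cdot\nabla$, each of these functions solves
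\begin{equation}\label{eqw}
w_s=\cL w-\alpha w+|y|^\sigma w^p.
\end{equation}
Let $\rho=e^{-|y|^2/4}$, let $\|\cdot\|$ be the norm of $L^2(\rho\,dy)$, and set $e(w)=|\nabla w|^2+w^2+|y|^\sigma w^{p+1}$ and
$$
I_1=\int(|\nabla w|^2+\alpha w^2)\rho, \qquad I_2=\int|y|^\sigma w^{p+1}\rho, \qquad E=\frac{I_1}{2}-\frac{I_2}{p+1}.
$$

\begin{lemma}\label{lem.energy}
For $w=w^{t_0}$, the energy $E$ is nonnegative and nonincreasing, and for $s_2\geq s_1>-\ln t_0$,
\begin{equation}\label{energy}
\int_{s_1}^\infty\|w_s\|^2ds+\int_{s_2}^{s_2+1}\!\!\int(1+|y|^2)e(w)\rho\,dy\,ds\leq C(N,p,\sigma)E(s_1).
\end{equation}
\end{lemma}
\begin{proof}
Multiplying \eqref{eqw} by $w_s\rho$ and by $w\rho$, we get $E'=-\|w_s\|^2$ and
\begin{equation}\label{virial}
\int ww_s\rho=I_2-I_1=\frac{p-1}{2}I_1-(p+1)E=\frac{p-1}{p+1}I_2-2E.
\end{equation}
If $t_0<T$, then $w\to0$ uniformly as $s\to\infty$, so $E\geq0$. The case $t_0=T$ follows by continuity in $t_0$. By \eqref{virial} and Young's inequality, $I:=I_1+I_2\leq C(E+\|w_s\|^2)$.

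Let $J_1=\int|y|^2|\nabla w|^2\rho$ and $J_2=\int|y|^{2+\sigma}w^{p+1}\rho$. The inequality $\||y|h\|\leq C(\|h\|+\|\nabla h\|)$ gives $\||y|w\|^2\leq CI$ and $\||y|^2w\|^2\leq C(I+J_1)$. The multipliers $|y|^2w\rho$ and $(y\cdot\nabla w)\rho$ then yield
$$
\int|y|^2ww_s\rho=J_2-J_1+O(I), \qquad \int(y\cdot\nabla w)w_s\rho=\frac{J_2}{2(p+1)}-\frac{J_1}{4}+O(I).
$$
Both left-hand sides are $O(\|w_s\|\sqrt{I+J_1})$, and the linear system for $(J_1,J_2)$ is invertible as $p>1$. Hence $J_1+J_2\leq C(I+\|w_s\|^2)$. Integration in $s$ gives \eqref{energy}.
\end{proof}

From now on $w=w^T$, and $\Theta\geq0$ denotes the limit of its energy as $s\to\infty$.

\subsection{Some preparatory lemmas}

\begin{lemma}\label{lem.hardy}
There is $\delta_0>0$ such that, if $u\geq0$ is a bounded solution in $B_2\times(-4,0]$ and $|x|^mu\leq\delta\leq\delta_0$ there, then $u\leq C(N,p,\sigma)\delta$ in $B_1\times[-1,0]$.
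\end{lemma}
\begin{proof}
We have $u_t-\Delta u\leq\delta_0^{p-1}|x|^{-2}u$, and $\|u\|_{L^2}\leq C\delta$ because $2m<N$. Fix a large $q_0$ and test with $u^{q-1}\chi^2$, where $\chi$ is a cut-off and $2\leq q\leq q_0$. If $\delta_0=\delta_0(q_0)$ is small, Hardy's inequality absorbs the potential. Finitely many steps of Moser's iteration then give $\|u(t)\|_{L^{q_0}(B_{3/2})}\leq C\delta$ for $t\geq-2$. For $q_0$ large, $|x|^\sigma u^{p-1}$ is therefore bounded in $L^\infty_tL^{q}_x$ for some $q>N/2$, and the local boundedness estimate finishes the proof.
\end{proof}

\begin{lemma}\label{lem.zero}
If $\Theta=0$, then $w(\cdot,s)\to0$ locally uniformly as $s\to\infty$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $|x_0|=1$, let $v>0$ be a smooth solution on $\overline B_{1/2}(x_0)\times[-1,0]$, and let $I$ be the integral of $e(v)$ over this cylinder. We claim that
\begin{equation}\label{epsreg}
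\min\{v(x_0,0),1\}^2\leq CI.
\end{equation}
Put $\beta=1/(p-1)$ and $\cQ=\overline B_{1/4}(x_0)\times[-1/16,0]$. For $(x_1,t_1)\in\cQ$ and $r=e^{-s/2}\leq1/64$, let $z(y,s)=r^{2\beta}v(x_1+ry,t_1-r^2)$. Then $z_s=\cL z-\beta z+Vz^p$, with $V=|x_1+ry|^\sigma$. Let $\chi=\chi_0(ry)$, where $\chi_0$ is a cut-off equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$. Writing $e_0=|\nabla z|^2+z^2+z^{p+1}$, define
$$
\widetilde E=\int\Big(\frac{|\nabla z|^2+\beta z^2}{2}-\frac{Vz^{p+1}}{p+1}\Big)\chi^2\rho, \qquad D=\int z_s^2\chi^2\rho,
$$
$$
S=\int e_0\chi^2\rho, \qquad h=\int_{r^{-1/2}\leq|y|\leq1/(4r)}e_0\rho.
$$
As $e^{-1/(4r)}$ decays faster than any power of $r$, we have $\int h\,ds\leq CI$. The derivatives of $\chi$ are bounded and supported in the region defining $h$, and $|V_s|\leq Cr|y|$ on the support of $\chi$. The first two identities in the proof of Lemma \ref{lem.energy} thus become
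$$
\widetilde E'\leq-\tfrac12D+Cr^{1/2}S+Ch, \qquad S\leq C\widetilde E+C'(D+h).
$$
So $\widetilde E'\leq-\frac14D+Cr^{1/2}\widetilde E+Ch$ for $r$ below a fixed $r_0$. Now $\widetilde E\leq CI$ for some $r\in[r_0/2,r_0]$, and $\widetilde E\to0$ as $s\to\infty$. Since $r^{1/2}$ is integrable in $s$, Gronwall's lemma gives $\widetilde E\leq CI$ and $\int D\,ds\leq CI$ on $\{r\leq r_0/2\}$. Consequently,
\begin{equation}\label{morrey}
\int_s^{s+1}S\leq CI \quad\text{whenever } e^{-s/2}\leq r_0/2.
\end{equation}

Let $\delta=8^{-2\beta}\min\{v(x_0,0),1\}$, let $d$ be the parabolic distance to the parabolic boundary of $\cQ$, and let $(x_1,t_1)$ maximize $d^{2\beta}v$. There is $\varrho\leq d(x_1,t_1)/2$ with $\varrho^{2\beta}v(x_1,t_1)=\delta$. In the backward cylinder of radius $\varrho$ with vertex $(x_1,t_1)$ we have $\varrho^{2\beta}v\leq4^\beta\delta$. By interior estimates, $\varrho^{2\beta}v\geq\delta/2$ in the cylinder of radius $\theta\varrho$, for a fixed small $\theta$. Then \eqref{morrey} with $e^{-s/2}=\theta\varrho$ gives \eqref{epsreg}.

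\emph{Step 2.} Let $\varepsilon>0$. By \eqref{energy} and $\Theta=0$, there is a time $t'<T$ at which $\int e(w)\rho\leq\varepsilon$. For $(T+t')/2\leq t_0\leq T$, the energy of $w^{t_0}$ at time $t'$ is at most $C\varepsilon$, since the scales are comparable and the Gaussian is narrower. Let $0<|x|\leq R\sqrt\tau$, with $t$ close to $T$, and apply \eqref{energy} with $t_0=t+|x|^2/R^2$. It shows that $v(x',t'')=|x|^mu(|x|x',t+|x|^2t'')$ has $I\leq C_R\varepsilon$ for $x_0=x/|x|$. By \eqref{epsreg}, $|y|^mw\to0$ locally uniformly. Lemma \ref{lem.hardy}, applied at the scale $\sqrt\tau$, removes the factor $|y|^m$.
\end{proof}

\begin{lemma}\label{lem.radial}
Let $u_0\in\cR$.

(a) $u(x,t)\leq C(N,p,\sigma)|x|^{-m}$ for $|x|^2\leq T\leq\infty$ and $0<t<T$.

(b) Let $T<\infty$ and $u^r(x,t)=r^mu(rx,T+r^2t)$. Every sequence $r\to0$ has a subsequence along which $u^r$ converges in $C^{2,1}_{\rm loc}((\real^N\setminus\{0\})\times(-\infty,0])$. For $t<0$ the limit is $(-t)^{-\alpha}f(|x|/\sqrt{-t})$, where $f\leq C\xi^{-m}$ is a positive nonincreasing solution to \eqref{SSODE}. Moreover, $\Theta>0$.

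(c) If $u_0$ is typical in $\cR$, then $|u_t|\leq C\zeta_0\leq C\tau^{-1}|x|^{-m}$ for $|x|^2\leq T/2\leq t<T$.
\end{lemma}
\begin{proof}
(a) Following Kaplan \cite{Ka63}, let $j(t)$ be the mean of $u(t)$ against the first Dirichlet eigenfunction of $B_r$. Then $j'\geq r^\sigma j^p-Cr^{-2}j$, so $j\leq Cr^{-m}$ if $r^2\leq\tau$. By monotonicity in $|x|$,
\begin{equation}\label{kaplan}
u\leq C(|x|^{-m}+\tau^{-\alpha}).
\end{equation}
After rescaling, it remains to bound $u(x_0,t)$ when $|x_0|=1\leq T<\infty$ and $\tau\leq1$. In $B_{1/2}(x_0)\times[T-1,T)$ we have $|x|^\sigma u^{p-1}\leq C\tau^{-1-\sigma/2}$, which is integrable in time as $\sigma<0$. So, up to a factor depending on $t$ and bounded above and below, $u$ is subcaloric there. If $\theta$ is small, $\big(\tau+\theta(\frac14-|x-x_0|^2)^2\big)^{-\alpha}$ is supercaloric, and by \eqref{kaplan} a fixed multiple of it dominates $u$ on the parabolic boundary. Hence $u(x_0,t)\leq C$.

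(b) Compactness follows from (a) and Schauder estimates, and the limit is self-similar because $\int^\infty\|w_s\|^2<\infty$. As $\|w(s)\|_\infty=w(0,s)$, Lemma \ref{lem.zero} and \eqref{lower} give $\Theta>0$. Since $2m+2<N$, \eqref{kaplan} allows dominated convergence in $I_2$. Integrating \eqref{virial} over unit intervals, we get $2\Theta=\frac{p-1}{p+1}\int|y|^\sigma f^{p+1}\rho$. So $f\not\equiv0$, and then $f>0$.

(c) Apply (a) to $u_\lambda$ with $\lambda=c_*\tau$, and use Lemma \ref{lem.typ}.
\end{proof}

\section{The main calculation. Proof of Theorem \ref{th.II}}\label{sec.II}

Let $P(\kappa)=\kappa^2-A\kappa+B$. The linearization at $U$ acts on powers by
\begin{equation}\label{powers}
\big(\Delta+pZ_0|x|^{-2}\big)|x|^{-m-\kappa}=P(\kappa)|x|^{-m-\kappa-2}.
\end{equation}
Near $U$ one therefore expects $u_t$ to behave like $|x|^{-m-\gamma}$, where $\gamma$ is the smaller root of $P$, while self-similar blow-up requires $|x|^{-m-2}$. This is why $\gamma$ has to be compared with $2$.

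When $A^2\geq4B$ we have $\gamma>B/A>\sigma+2$. Since
$$
P(\kappa)=\kappa^2-(N-2)(\kappa-\sigma-2)+m(2\kappa-\sigma-2),
$$
it follows that $\gamma$ decreases strictly with $p$. At $p=p_{JL}(\sigma)$ we have $\gamma=A/2$. As $4B=2(\sigma+2)(N-2+A)$, this value is below $2$ exactly when $N<2(2-\sigma)/(\sigma+2)$. In the other case $A\geq4$ for $p\geq p_{JL}(\sigma)$, and $\gamma\leq2$ amounts to $P(2)=\sigma(N-2)+4+(2-\sigma)m\leq0$, that is, to $p\geq\overline{p_L}(\sigma)$. In summary,
\begin{equation}\label{dicho}
p\geq p_*\iff A^2\geq4B \ \text{ and } \ \gamma\leq2,
\end{equation}
and both inequalities on the right are strict for $p>p_*$.

Write $r=|x|$ and $\eta=\ln r$. For functions of $\eta$, primes denote $\partial_\eta$. If $v$ solves \eqref{eq1}, then $g=v/U$ satisfies
\begin{equation}\label{eqg}
r^2g_t=g''+Ag'+\Delta_{S^{N-1}}g+F(g), \qquad F(g):=Z_0(g^p-g).
\end{equation}
Likewise, with $\eta=\ln\xi$ and $g=f/U$, Eq. \eqref{SSODE} becomes
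\begin{equation}\label{ODEg}
(\omega g')'+\omega F(g)=0, \qquad \omega:=e^{A\eta-X/2}, \quad X:=\tfrac12e^{2\eta}, \quad \omega'=(A-X)\omega.
\end{equation}
If $f$ is nonincreasing, then $g'\leq mg$. Thus, wherever $g'\geq0$, the functions $g$, $g'$, $g''$ grow at most exponentially as $\eta\to\infty$, and boundary terms containing $\omega$ vanish there.

\begin{lemma}\label{lem.noprof}
Let $p\geq p_*$, and let $f$ be a positive nonincreasing solution to \eqref{SSODE} with $\xi^mf$ bounded near $\xi=0$. Then $f=U$.
\end{lemma}
\begin{proof}
Near $\eta=-\infty$ the functions $g$, $g'$, $g''$ are bounded, and $\mathcal H=\frac12g'^2+\int_1^gF\geq0$ satisfies $\mathcal H'=-(A-X)g'^2$. Hence $g'\to0$ and $g$ tends to $0$ or $1$ as $\eta\to-\infty$. In the second case $\mathcal H$ vanishes near $-\infty$, so $g\equiv1$.

Suppose $g\to0$. By \eqref{ODEg}, $h=g'$ is positive on a maximal interval $(-\infty,\eta_1)$, $\eta_1\leq\infty$. All integrals below are taken over it, and there are no boundary terms. Put $\vartheta=h'+\gamma h$ and $q=h^2/g$. We have
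$$
(\omega h')'+\omega(F'(g)-2X)h=0, \qquad F'(g)-B=pF(g)/g.
$$
Multiplying the first equation by $h$, and using $2\int\omega hh'=-\int(A-X)\omega h^2$ and $P(\gamma)=0$, we find
$$
\int\omega\vartheta^2=\int\omega h^2\big(F'(g)-B+(\gamma-2)X\big)\leq p\int\omega qF(g).
$$
Multiplying \eqref{ODEg} by $q$, we find
$$
\int\omega qF(g)=\int\omega hq'=\int\omega(2q\vartheta-2\gamma qh-q^2).
$$
Finally, $q\leq mh$ and $\gamma>(p-1)m$, so $\gamma h\geq(p-1)q$. Altogether,
$$
\int\omega\big[(\vartheta-pq)^2+p(p-1)q^2\big]\leq0,
$$
which is impossible.
\end{proof}

For the rest of this section $p>p_*$. A bar denotes the mean over spheres centered at the origin. By convexity $F(g)\geq B(g-1)$, so \eqref{eqg} gives
$$
(\partial_\eta+\gamma)(\partial_\eta+A-\gamma)(\bar g-1)\leq r^2\bar g_t.
$$
Both $\gamma$ and $A-\gamma$ are positive, and $\bar g$, $\bar g'$ are bounded as $\eta\to-\infty$. Two integrations from $-\infty$ yield, at each time,
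\begin{equation}\label{overdamp}
\bar g\leq1+\frac1B\sup_{|x|\leq r}|x|^2|g_t| \quad\text{at radius } r.
\end{equation}

We also need some classical properties of $G=Q/U$ (compare \cite{Wa93}), which we derive quickly. For the equation $G''+AG'+F(G)=0$ the energy $\mathcal H$ decreases. So its bounded nonnegative solutions on $\real$ are $0$, $1$ and the translates of $G$, and $G$ goes from the saddle $0$ to the sink $1$. The argument for \eqref{overdamp} gives $G<1$. The function $H=e^{\gamma\eta}G'$ solves
\begin{equation}\label{eqH}
H''+(A-2\gamma)H'=(B-F'(G))H,
\end{equation}
where $B-F'(G)$ is positive and decays exponentially at $+\infty$. Hence $H$ is positive and increasing. Since $A>2\gamma$, the ratio $H'/H$ is bounded and decays exponentially at $+\infty$. We multiply $H$ by a constant so that $H(\infty)=1$. Then $\ln H$ and its first two derivatives decay exponentially at $+\infty$. Also, $G'$ is comparable to $e^{m\eta}$ for $\eta\leq0$ and to $e^{-\gamma\eta}$ for $\eta\geq0$.

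The next lemma describes solutions which are almost stationary and almost radial at small scales.

\begin{lemma}\label{lem.slow}
Let $K>0$ and $0<\delta<\min\{m,1\}$. There are $r_1\in(0,1)$ and $c,C>0$, depending only on $K,\delta,N,p,\sigma$, with the following property. Let $v$ be a positive solution on $(0,T')$, with $T'<\infty$, and suppose that for some $t_1\in(0,T')$
\begin{equation}\label{slow}
r^{m+2}|v_t|+r^m\osc_{\partial B_r}v\leq Kr^\delta \quad\text{in } B_1\times[t_1,T').
\end{equation}
Suppose also that, for every $t\in[t_1,T')$, $\bar g=G(0)$ at some radius $\ell(t)\leq r_1/2$. Then $\ell$ is unique and of class $C^1$, and in $\cQ=B_{r_1}\times[t_1,T')$ we have:

(a) $|g-G(\ln(r/\ell))|\leq Cr^\delta$.

(b) Let $\zeta$ solve the linearization at $v$ and be bounded on compact time intervals. If $b>0$ and $\zeta\geq b(r+\ell)^{-m-\gamma}$ on the parabolic boundary of $\cQ$, then $\zeta\geq cb(r+\ell)^{-m-\gamma}$ in $\cQ$. If this applies to $\zeta=v_t$, then $\frac{d}{dt}\ell^\gamma\leq-cb$.

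(c) If $\ell\to0$ as $t\to T'$, then $\ell^mv(\ell y,t)\to Q(y)$ locally uniformly, and $\ell^\gamma/(T'-t)$ has a finite limit. If this limit is positive, $v_t$ has a positive lower bound near $(0,T')$.
\end{lemma}
\begin{proof}
\emph{Step 1: the shape at fixed time.} By \eqref{overdamp} and \eqref{slow}, $g\leq C$, and so $|\bar g''+A\bar g'+F(\bar g)|\leq Ce^{\delta\eta}$. Thus translates of such functions $\bar g$, centered at points tending to $-\infty$, converge along subsequences in $C^1_{\rm loc}$ to $0$, $1$ or a translate of $G$. Given a small $\varepsilon$, we can therefore choose $r_1$ so that, for $r\leq r_1$, we have $\bar g\leq1+\varepsilon$, and $\bar g'>0$ wherever $\varepsilon\leq\bar g\leq1-\varepsilon$. So $\bar g$ crosses this range only once, and $\ell$ is unique and $C^1$. Decreasing $r_1$, we also get that
$$
D(\eta)=\bar g(\eta+\ln\ell)-G(\eta) \quad\text{satisfies}\quad |D|\leq\varepsilon \ \text{ for } \eta\leq\ln(r_1/\ell).
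$$
For the same reason, the value of $\bar g'$ at $r=\ell$ is comparable to $G'(0)$ and tends to it if $\ell\to0$. Differentiating the definition of $\ell$,
\begin{equation}\label{ldot}
\frac{\dot\ell}{\ell}=-\frac{\bar g_t}{\bar g'}\Big|_{r=\ell}, \qquad \frac{|\dot\ell|}{\ell}\leq C\ell^{\delta-2}.
\end{equation}

Now $D''+AD'+F'(G)D=\mathcal N$, where $|\mathcal N|\leq C\ell^\delta e^{\delta\eta}+o(1)|D|$ as $\varepsilon\to0$. Also $D(0)=0$, and $D,D'=O(e^{m\eta})$ at $-\infty$. Hence
$$
D(\eta)=G'(\eta)\int_0^\eta\frac{e^{-A\eta_1}}{G'(\eta_1)^2}\int_{-\infty}^{\eta_1}e^{A\eta_2}G'(\eta_2)\mathcal N(\eta_2)\,d\eta_2\,d\eta_1.
$$
Since $0<\delta<m$, the bounds on $G'$ give $\sup e^{-\delta\eta}|D|\leq C\sup e^{-\delta\eta}|\mathcal N|$. The left-hand side is finite, so for small $\varepsilon$ it is at most $C\ell^\delta$. Together with \eqref{slow}, this proves (a).

\emph{Step 2: an approximate solution of the linearized equation.} Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put
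$$
\ell_1=\ell^{1-\delta/4}, \qquad \mu=\chi(r/\ell_1)\ln H(\ln(r/\ell)), \qquad \Psi=r^{-m-\gamma}e^{\mu}.
$$
Then $\Psi$ is comparable to $(r+\ell)^{-m-\gamma}$, we have $0\leq\mu'\leq C$, and
$$
\frac{r^2}{\Psi}\big(\Delta+pr^\sigma v^{p-1}-\partial_t\big)\Psi=\mu''+\mu'^2+(A-2\gamma)\mu'+F'(g)-B-r^2\mu_t.
$$
We claim that the right-hand side is $O(r^{\delta_1})$ for some $\delta_1>0$. The last term vanishes for $r\geq2\ell_1$, and elsewhere, by \eqref{ldot}, it is at most $Cr^2\ell^{\delta-2}\leq Cr^{2\delta/(4-\delta)}$. For $r\leq\ell_1$, the other terms add up to $F'(g)-F'(G)$ by \eqref{eqH}, and we use (a). For $r\geq\ell_1$ they differ from $F'(g)-F'(G)$ by at most a constant times a positive power of $\ell/r\leq r^{\delta/4}$. This proves the claim.

Let $\cM=\partial_t-\Delta-2\nabla\ln\Psi\cdot\nabla$. If $\zeta$ solves the linearized equation, then $h=\zeta/\Psi$ solves $\cM h=qh$, with $|q|\leq Cr^{\delta_1-2}$. For $\kappa>0$,
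\begin{equation}\label{Mpow}
\cM r^\kappa=-\kappa(\kappa+A-2\gamma+2\mu')r^{\kappa-2}\leq-\kappa^2r^{\kappa-2}.
\end{equation}
Take $C_1$ large, and reduce $r_1$ so that $C_1r_1^{\delta_1}\leq1/2$. Then $\Psi(1-C_1r^{\delta_1})$ is a supersolution and $\Psi(1+C_1r^{\delta_1})$ is a subsolution of the linearized equation in $\cQ$. This gives the first part of (b). From now on $h=v_t/\Psi$. The supersolution shows that $h$ is bounded in $\cQ$. By \eqref{ldot}, there is a constant $k_0>0$ such that
\begin{equation}\label{law}
\frac{d}{dt}\ell^\gamma=-k_0\,\frac{\bar h}{\bar g'}\Big|_{r=\ell},
\end{equation}
which gives the second part of (b).

\emph{Step 3: $h$ has a limit at $(0,T')$.} Let $\cQ_\varrho=B_\varrho\times[T'-\varrho^2,T')$, and let $\Omega(\varrho)$ be the oscillation of $h$ in $\cQ_\varrho$. By \eqref{Mpow}, for $C_2$ large the functions
$$
\sup_{\cQ_\varrho}h-h+C_2(\varrho^{\delta_1}-r^{\delta_1}), \qquad h-\inf_{\cQ_\varrho}h+C_2(\varrho^{\delta_1}-r^{\delta_1})
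$$
are nonnegative supersolutions for $\cM$, and their sum is at least $\Omega(\varrho)$. For $\varrho/4<r<\varrho$ the drift of $\cM$ is $O(1/\varrho)$. By the weak Harnack inequality in this annulus, one of the two functions is at least $c\,\Omega(\varrho)$ on $\partial B_{\varrho/2}\times[t_\varrho,T')$, where $t_\varrho=T'-\varrho^2/2$. We compare it in $B_{\varrho/2}\times[t_\varrho,T')$ with the subsolution
$$
\frac{c\,\Omega(\varrho)}{2\varrho^2}\Big(r^2+4(t-t_\varrho)-\frac{\varrho^2}{4}\Big).
$$
The origin can be ignored in this comparison, because $\cM\ln(1/r)\geq0$. We obtain
$$
\Omega(\varrho/2)\leq(1-3c/8)\,\Omega(\varrho)+C_2\varrho^{\delta_1},
$$
so $\Omega(\varrho)\to0$.

If $\ell\to0$, \eqref{law} now shows that $\ell^\gamma/(T'-t)$ converges to a positive multiple of the limit of $h$. If that limit is positive, $v_t=h\Psi$ has a positive lower bound near $(0,T')$. Finally, by \eqref{ldot}, $\ell$ changes by a factor $1+o(1)$ on time intervals of length $O(\ell^2)$. So (a), Lemma \ref{lem.hardy} and H\"older estimates at the scale $\ell$ give the convergence to $Q$.
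\end{proof}

We now fix some constants. Take $\gamma'\in(\gamma,\min\{2,A/2\})$, so that $P(\gamma')<0$. Take $0<\delta<\min\{m,1,2-\gamma'\}$ such that, if $B<N-1$, also $P(-\delta)<N-1$. By \eqref{powers}, there is $\varepsilon_0\in(0,1)$ such that, for the operator $\partial_t-\Delta-p|x|^\sigma((1+\varepsilon_0)U)^{p-1}$,
\begin{equation}\label{barriers}
\begin{split}
&r^{-m-\gamma'} \text{ is a supersolution},\\
&r^{-m+\delta-1}\,x\cdot e \text{ is a supersolution in } \{x\cdot e>0\}, \text{ if } |e|=1 \text{ and } B<N-1.
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th.II}: the behavior of $u$]
By Lemma \ref{lem.radial}(a), $u$ is bounded away from the origin. By Lemmas \ref{lem.radial}(b) and \ref{lem.noprof}, the rescalings of $u$ around $(0,T)$ converge to $U$. This is the second line of \eqref{behII}. It also shows that $r^{m+2}u_t\to0$ as $(x,t)\to(0,T)$ within $\{r\geq\theta\sqrt\tau\}$, for each $\theta>0$. For $r\leq\theta\sqrt\tau$, Lemma \ref{lem.radial}(c) gives $r^{m+2}|u_t|\leq C\theta^2$. Hence $r^{m+2}u_t\to0$ as $(x,t)\to(0,T)$.

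By \eqref{overdamp}, $u\leq(1+\varepsilon_0)U$ in some cylinder $B_{r_0}\times[t_0,T)$. Since $u_t$ is bounded on its parabolic boundary, \eqref{barriers} gives
\begin{equation}\label{utsub}
|u_t|\leq Cr^{-m-\gamma'} \quad\text{in } B_{r_0}\times[t_0,T).
\end{equation}
So \eqref{slow} holds after rescaling. As $w\to U$, a radius $\ell(t)\to0$ as in Lemma \ref{lem.slow} exists for $t$ close to $T$.

The function $\zeta_0\geq e^{t\Delta}\varphi$ has a positive lower bound on bounded sets. Thus Lemma \ref{lem.slow}(b) and Lemma \ref{lem.radial}(c) give, at $r=\ell$,
$$
c\,\ell^{-m-\gamma}\leq\zeta_0\leq C\tau^{-1}\ell^{-m}.
$$
Therefore $\ell^\gamma\geq c\tau$, and the limit in Lemma \ref{lem.slow}(c) is positive. This gives the first line of \eqref{behII} locally uniformly, and then uniformly because $u\leq C(r^{-m}+1)$. We also learn that $u_t$ has a positive lower bound near $(0,T)$.
\end{proof}

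\begin{proof}[Proof of Theorem \ref{th.II}: stability]
We prove (a) and (b) together. Let $\varepsilon$ be small in terms of $\varepsilon_0$. Since $\gamma'<2$, by \eqref{utsub} and a rescaling we may assume that $T\geq2$ and
$$
0<c_1\leq u_t\leq\varepsilon r^{-m-\gamma'} \quad\text{in } \overline B_1\times[T-1,T).
$$
Then $u\leq(1+\varepsilon_0/2)U$ there, by \eqref{overdamp}. Let $M$ bound both $u$ and $2U$ on $\{r\geq1/2\}$.

Let $\nu>0$ be small, and let $v$ be the solution with datum $v_0$. Let $T'\leq\min\{T(v_0),T+\nu\}$ be the largest time such that, on $[T-1,T')$,
\begin{equation}\label{boot}
v\leq(1+\varepsilon_0)U \ \text{ for } r\leq1, \qquad v\leq M+1 \ \text{ for } r\geq1.
\end{equation}
If $v_0$ is close to $u_0$, then $T'>T-\nu$, and on $[T-1,T-\nu]$ the functions $v$, $v_t$, $\min\{r,1\}\nabla v$ are uniformly close to those of $u$. By \eqref{boot} and Schauder estimates, $v$, $\nabla v$ and $v_t$ are H\"older continuous on $\{r\geq1\}\times[T-1/2,T')$, uniformly in $v$ and $\nu$. We fix $\nu$ small, and then take $v_0$ close to $u_0$. We obtain $v\leq M+1/2$ for $r\geq1$ and, on the parabolic boundary of $B_1\times[T-1,T')$,
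\begin{equation}\label{bdry}
c_1/2\leq v_t\leq2\varepsilon r^{-m-\gamma'}, \qquad |v(x,t)-v(x^e,t)|\leq\varepsilon r^{-m+\delta-1}|x\cdot e|.
\end{equation}
Here $e$ is any unit vector and $x^e=x-2(x\cdot e)e$. The last bound holds because $u$ is radial, so that $r$ times the tangential gradient of $v$ is small, and because $\delta<m$.

Both $v_t$ and $v(x,t)-v(x^e,t)$ solve linear equations with potentials between $0$ and $p|x|^\sigma((1+\varepsilon_0)U)^{p-1}$. By \eqref{barriers} and comparison, in the ball and in half balls, \eqref{bdry} holds in all of $B_1\times[T-1,T')$. In case (a) its second part is trivial. Any two points of a sphere are exchanged by a reflection, so $r^m\osc_{\partial B_r}v\leq\varepsilon r^\delta$. Now \eqref{overdamp} gives $v\leq(1+C\varepsilon)U\leq(1+\varepsilon_0/2)U$ in $B_1$. Both bounds in \eqref{boot} have been improved. Hence $T'=\min\{T(v_0),T+\nu\}$, and \eqref{slow} holds with $K=1$.

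It remains to show that $v$ blows up. Let $r_1$ be given by Lemma \ref{lem.slow}, and fix $t_1\in(T-1,T)$ such that $u(\cdot,t_1)/U>G(0)$ at some radius below $r_1/2$. For $v_0$ close to $u_0$ the same holds for $v$ at time $t_1$, and at all later times since $v_t>0$. So the lemma applies to $v$. Write $\ell_u$ and $\ell_v$ for the radii of the two solutions. For fixed $t<T$, $\ell_v(t)\to\ell_u(t)$ as $v_0\to u_0$. As $v_t\geq c_1/2$, part (b) of the lemma gives $\frac{d}{dt}\ell_v^\gamma\leq-c_2$, with $c_2>0$ independent of $v$. Thus
$$
T'\leq t+\ell_v(t)^\gamma/c_2 \quad\text{for } t_1\leq t<T'.
$$
Taking $t$ close to $T$, and then $v_0$ closer to $u_0$, we get $T'<T+\nu$. This means that $T'=T(v_0)$.

If $\ell_v$ had a positive limit, $v$ would be bounded, by \eqref{boot} and Lemmas \ref{lem.slow}(a) and \ref{lem.hardy}. So $\ell_v\to0$, and $\ell_v^\gamma/(T'-t)$ has a finite limit, which is at least $c_2$. Now \eqref{behII} for $v$ follows from Lemma \ref{lem.slow}(a), (c) and \eqref{boot}.
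\end{proof}

\begin{proof}[Proof of Theorem \ref{th.II}: instability]
Let $B>N-1$, and let $v_0-u_0$ be nonnegative, nonzero and supported in $\{x\cdot e>0\}$. By the strong maximum principle, $v(x,t)-v(x^e,t)>0$ in this half space for $t>0$. Suppose that $v$ satisfies \eqref{behII}. In the self-similar variables of $v$, this difference becomes a positive function $z$ with
$$
z\to0, \qquad z_s=\cL z+\big(pZ_0|y|^{-2}-\alpha+o(1)\big)z \qquad\text{as } s\to\infty,
$$
uniformly on every half annulus. On the function $U(y)b(|y|)\,y\cdot e/|y|$, the quadratic form of $\cL+pZ_0|y|^{-2}-\alpha$ in $L^2(\rho\,dy)$ is a positive multiple of
$$
\int_0^\infty\Big(\frac{B-N+1}{\xi^2}b^2-b_\xi^2\Big)\xi^{A+1}e^{-\xi^2/4}\,d\xi.
$$
Since $A>0$, this is positive when $b\in C_c^\infty(0,\infty)$ is a suitable cut-off of the constant $1$. So the operator has a positive principal Dirichlet eigenvalue on some half annulus. Pairing $z$ with the eigenfunction, we see that $z$ grows exponentially, a contradiction.
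\end{proof}

\section{Below the threshold: proof of Theorems \ref{th.I} and \ref{th.prof}}\label{sec.I}

In this section $p<p_*$ and $u_0$ is typical. In the variables of $w$, put $\Phi=\tau^{\alpha+1}\zeta_0$ and $\Lambda w=\alpha w+\frac y2\cdot\nabla w$. By \eqref{lin} and \eqref{typ}, for large $s$,
\begin{equation}\label{eqPhi}
\Phi_s=\c L\Phi+\big(p|y|^\sigma w^{p-1}-\alpha-1\big)\Phi, \qquad |w_s+\Lambda w|\leq C\Phi.
\end{equation}
The key step is to show that a positive perturbation grows at least as fast as a shift of the blow-up time would.

\begin{lemma}\label{lem.growth}
If $\Theta>0$, then $\liminf_{s\to\infty}\inf_{B_R}\Phi(\cdot,s)>0$ for every $R$.
\end{lemma}
\begin{proof}
As $\zeta_0$ is positive and supercaloric, the heat kernel gives
\begin{equation}\label{harnack}
\inf_{B_R}\Phi(\cdot,s')\geq c(R,n)\int_{B_R}\Phi(\cdot,s) \quad\text{for } 1\leq s'-s\leq n.
\end{equation}
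So it suffices to bound $M(s)=\int_{B_1}\Phi(\cdot,s)$ from below. If this is not possible, let $s_k\to\infty$ be the first time at which $M=1/k$. Put
$$
w_k=w(\cdot,s_k+\cdot), \qquad l_k=\ln\big(k\Phi(\cdot,s_k+\cdot)\big).
$$
By \eqref{harnack}, for all $R,n\geq1$ and $k$ large,
\begin{equation}\label{logb}
l_k\geq-C_R \ \text{ in } B_R\times[-n,0], \qquad \int_{B_R}e^{l_k(\cdot,s)}\leq C_{R,n} \ \text{ for } -n\leq s\leq-1,
\end{equation}
where $C_R$ does not depend on $n$. In particular, $l_k(\cdot,s)$ is bounded in every $L^q(B_R)$, $q<\infty$, uniformly for $s\in[-n,-1]$. Dividing \eqref{eqPhi} by $\Phi$ and completing a square, we have, for compactly supported $\psi\in H^1$,
\begin{equation}\label{logineq}
\int\psi^2\,\partial_sl_k\,\rho\geq\int\Big(\big(p|y|^\sigma w_k^{p-1}-\alpha-1\big)\psi^2-|\nabla\psi|^2\Big)\rho.
\end{equation}

By \eqref{energy}, a subsequence of $w_k$ converges to a function $W(y)\geq0$, weakly in $H^1_{\rm loc}(\real^{N+1})$, almost everywhere, and strongly in $L^{2+2/N}_{\rm loc}$. The limit is a weak stationary solution of \eqref{eqw} with $|y|^\sigma W^{p+1}\in L^1_{\rm loc}$. By \eqref{logb}, $\Phi(\cdot,s_k+\cdot)\to0$ in $L^1_{\rm loc}$ for $s\leq-1$, so \eqref{eqPhi} gives $\Lambda W=0$. Thus $W=|y|^{-m}W_1(y/|y|)$, where $-\Delta_{S^{N-1}}W_1+Z_0W_1=W_1^p$. Testing with $W_1$, which is justified by truncation, we get $\int W_1^{p+1}\geq Z_0\int W_1^2$.

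\emph{We claim that $W=0$.} There is $b\in C_c^\infty(0,\infty)$ such that
$$
J(b):=\int_0^\infty\Big(\frac{B}{\xi^2}b^2-b_\xi^2-b^2\Big)\xi^{A+1}e^{-\xi^2/4}\,d\xi>0.
$$
If $A^2<4B$, this follows from the optimality of Hardy's constant $A^2/4$ and scaling. Otherwise $\gamma>2$ by \eqref{dicho}, and
$$
J(\xi^{-\gamma}\chi)=\int_0^\infty\Big(\frac{\gamma-2}{2}\chi^2-\chi_\xi^2\Big)\xi^{A+1-2\gamma}e^{-\xi^2/4}\,d\xi.
$$
As $A\geq2\gamma$, this is positive for a logarithmic cut-off $\chi$ of the constant $1$.

Take $\psi=Wb(|y|)$. Testing the equation of $W$ with $Wb^2\rho$, we find
\begin{align*}
\int\Big(\big(p|y|^\sigma W^{p-1}-\alpha-1\big)\psi^2-|\nabla\psi|^2\Big)\rho
&=\int\Big((p-1)|y|^\sigma W^{p+1}b^2-W^2(b_\xi^2+b^2)\Big)\rho\\
&\geq J(b)\int W_1^2.
\end{align*}
We integrate \eqref{logineq} over $[-n,-1]$ and use Fatou's lemma:
$$
(n-1)J(b)\int W_1^2\leq\liminf_{k\to\infty}\int\psi^2\big(l_k(\cdot,-1)-l_k(\cdot,-n)\big)\rho.
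$$
By \eqref{logb} and $\psi^2\in L^{1+1/N}$, the right-hand side is bounded independently of $n$. The claim follows.

\emph{It remains to exclude concentration.} Let $\chi\in C_c^\infty(\real^N\times(-4,-1))$, and now take $\psi=w_k\chi$. Since $w_k\to0$ in $L^{2+2/N}_{\rm loc}$ and $\psi_s$ is bounded in $L^2$, \eqref{logb} gives
$$
\iint\psi^2\,\partial_sl_k\,\rho=-2\iint\psi\psi_sl_k\rho\to0.
$$
Using \eqref{logineq}, and then \eqref{eqw} multiplied by $w_k\chi^2\rho$, we obtain
$$
p\iint|y|^\sigma w_k^{p+1}\chi^2\rho\leq\iint|\nabla\psi|^2\rho+o(1)=\iint|y|^\sigma w_k^{p+1}\chi^2\rho+o(1).
$$
Hence these integrals tend to zero. The weight $|y|^2$ in \eqref{energy} controls the tails, so $\int_{s_k-3}^{s_k-2}I_2\,ds\to0$. By \eqref{virial}, $\Theta=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.I}]
The function $u_\lambda^p$ is a subsolution of the linearization at $u_\lambda$, and initially $u_\lambda^p\leq C\varphi$ for $\lambda\leq c_*T$. So $\partial_\lambda u_\lambda\geq cu_\lambda^p$. By \eqref{typ}, $u_\lambda(x,t)$ is finite for $0\leq\lambda\leq c_*\tau$. Integrating in $\lambda$, we get $u^{p-1}\leq C/\tau$, which is the first bound in \eqref{typeI}.

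If $\Theta=0$, the second bound follows from Lemma \ref{lem.zero}. Let $\Theta>0$. Fix $R$, a time $t$ close to $T$ and $\lambda\in[0,c_*\tau]$. With $\varrho=\sqrt\tau$, consider on $B_{2R}\times[-1,0]$ the functions
$$
v(x,t')=\varrho^mu_\lambda(\varrho x,t+\varrho^2t'), \qquad \zeta(x,t')=\varrho^{m+2}\zeta_\lambda(\varrho x,t+\varrho^2t').
$$
By Lemmas \ref{lem.typ} and \ref{lem.growth}, $\zeta\geq c>0$. Here and below, constants may depend on $R$, but not on $t$ or $\lambda$.

Let $\mathcal D=\partial_{t'}-\Delta-p|x|^\sigma v^{p-1}$, so that $\mathcal D\zeta=0$. Let $0\leq\chi\leq1$ be a cut-off which vanishes near the parabolic boundary and equals $1$ on $B_R\times\{0\}$. For $1<q\leq p$ and $n\geq2$, the term $-q(q-1)\chi^nv^{q-2}|\nabla v|^2$ absorbs the mixed term in $\mathcal D(\chi^nv^q)$, and we are left with
$$
\mathcal D(\chi^nv^q)\leq-(p-q)(2R)^\sigma\chi^nv^{p+q-1}+C\chi^{n-2}v^q.
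$$
For $q=(p+1)/2$ and $n$ large, Young's inequality then gives $\mathcal D(\chi^{n+2}v^p+\chi^nv^q)\leq C$. Comparison with $C'(1+t')\zeta$ yields $v^p\leq C'\zeta$ on $B_R\times\{0\}$. In the original variables this reads
$$
\partial_\lambda u_\lambda(x,t)\geq c\,\tau^{\sigma/2}u_\lambda(x,t)^p \quad\text{for } |x|\leq R\sqrt\tau, \quad 0\leq\lambda\leq c_*\tau.
$$
Integration in $\lambda$ gives $u^{p-1}\leq C\tau^{-1-\sigma/2}$, which is the second bound in \eqref{typeI}. The remaining assertions follow from the remarks after \eqref{typical}.
\end{proof}

One more lemma is needed for Theorem \ref{th.prof}.

\begin{lemma}\label{lem.unique}
Eq. \eqref{SSODE} has at most one positive, bounded, nonincreasing solution $f$ for which $\xi^mf$ is nondecreasing.
\end{lemma}
\begin{proof}
Let $g=f/U$. The function $g'\geq0$ is a nontrivial solution of a linear second order equation, so $g'>0$. Put $Y=g'/g\in(0,m]$. Dividing \eqref{ODEg} by $\omega g$ and differentiating, we get
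$$
(\omega g^2Y')'=\omega g^2Y\,(2X-Bg^{p-1}).
$$
The ratio $g^{p-1}/X=C\xi^\sigma f^{p-1}$ decreases strictly from $\infty$ to $0$. So $\omega g^2Y'$ first decreases and then increases. It vanishes at $\pm\infty$, and therefore $Y'<0$.

Let $f_1$ and $f_2$ be two different solutions as in the statement. A bounded solution is determined by its value at $0$, so we may assume $f_1(0)>f_2(0)$. Define
$$
\mathcal W=\omega(g_1'g_2-g_2'g_1), \qquad \mathcal K=\omega\big(g_1'F(g_2)-g_2'F(g_1)\big).
$$
Both vanish at $\pm\infty$, and by \eqref{ODEg}
$$
\mathcal W'=Z_0\,\omega g_1g_2\big(g_2^{p-1}-g_1^{p-1}\big), \qquad \mathcal K'=pY_1Y_2\,\mathcal W'.
$$
Thus $\mathcal W<0$ on a maximal interval $(-\infty,\eta_1)$. Integrating by parts,
$$
\mathcal K(\eta_1)=-p\int_{-\infty}^{\eta_1}(Y_1Y_2)'\,\mathcal W<0.
$$
This excludes $\eta_1=\infty$. If $\eta_1$ is finite, then $Y_1=Y_2$ at $\eta_1$, and so $\mathcal K(\eta_1)=Y_1\mathcal W'(\eta_1)\geq0$. This is again a contradiction.
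\end{proof}

\begin{proof}[Proof of Theorem \ref{th.prof}: convergence]
Let $u_0$ be typical in $\cR$. By Theorem \ref{th.I}, $w$ is bounded. By Lemma \ref{lem.radial}(b) and H\"older estimates, every sequence $s_k\to\infty$ has a subsequence along which $w(\cdot,s_k+\cdot)$ converges locally uniformly to a positive, bounded, nonincreasing profile $f\leq C\xi^{-m}$. By monotonicity in $|y|$, the convergence is uniform in $y$.

By Lemmas \ref{lem.radial} and \ref{lem.growth}, we may also assume that $\Phi(\cdot,s_k+\cdot)$ converges for $y\neq0$ to a function $0<\Phi_\infty\leq C|y|^{-m}$. It solves
$$
\partial_s\Phi_\infty=\mathcal A\Phi_\infty \quad\text{for all } s\in\real, \qquad \mathcal A:=\cL+p|y|^\sigma f^{p-1}-\alpha-1.
$$
Differentiating the self-similar solution in time, we see that $\mathcal A\Lambda f=0$. Moreover, $\Lambda f>0$ near the origin. If $\Lambda f$ had a first zero $\xi_1$, the principal Dirichlet eigenvalue of $\mathcal A$ would vanish on $B_{\xi_1}$. It would then be positive on $B_{\xi_1+1}$, and also on $B_{\xi_1+1}\setminus\overline B_\varepsilon$ for small $\varepsilon$. So $\Phi_\infty$ would grow exponentially, which it does not.

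Hence $\Lambda f>0$, that is, $g=f/U$ is increasing. Since typical data exist, this proves the existence of $f_*$. Lemma \ref{lem.unique} gives uniqueness, and with it the convergence as $s\to\infty$. The increasing function $g$ is bounded, and $\int\omega F(g)=0$ by \eqref{ODEg}, so its limit $K_*$ exceeds $1$. By Lemma \ref{lem.radial}(b), the rescalings $u^r$ converge up to $t=0$ to $u_*=(-t)^{-\alpha}f_*(|x|/\sqrt{-t})$. As $u_*(\cdot,0)=K_*U$, the proof of \eqref{behI} is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.prof}: stability]
It suffices to show that every $v_0\in\cR$ near $u_0$ is typical in $\cR$, with $\varphi\equiv1$.

We have $\partial_tu_*>0$ for $t<0$, and $\partial_tu_*=F(K_*)U|x|^{-2}>0$ at $t=0$. Since $u^r\to u_*$, after rescaling we may assume that $T\geq4$ and that $u_t\geq c_1>0$ on the parabolic boundary of $B_1\times[T-1,T)$. For $v_0\in\cR$ near $u_0$, we have $T_v:=T(v_0)>T-1/2$. By Lemma \ref{lem.radial}(a), $v$ and $v_t$ are bounded and H\"older continuous on $\{|x|\geq1/2\}\times[T-1,T_v)$, uniformly in $v$. Let $\nu>0$ be small, and then let $v_0$ be close to $u_0$, so that in particular $T_v>T-\nu$. Then $v_t\geq c_1/2$ on the parabolic boundary of $B_1\times[T-1,\min\{T_v,T+\nu\})$, and hence in the whole cylinder.

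We claim that $T_v\leq T+\nu$ if $v_0$ is close enough to $u_0$. Suppose not. Fix $K\in(1,K_*)$ and $r_2<1$ such that $u(\cdot,T)>KU$ for $0<|x|\leq r_2$, and let $r_1<r_2$. Since $v_t>0$, for $v_0$ close to $u_0$ we have $g=v/U\geq K$ on $\{r_1\leq|x|\leq r_2\}\times[T,T+\nu]$. By Lemma \ref{lem.radial}(a) and interior estimates, $g$ and $g'$ are bounded there, independently of $r_1$. Integrating \eqref{eqg} in $\eta$ and $t$ gives $\nu F(K)\ln(r_2/r_1)\leq C$. This is false for small $r_1$, and the claim follows.

Let $\zeta$ solve the linearization at $v$ with datum $1$, and let $S(t)$ be its supremum over $\{|x|\geq1\}\times[T-1,t]$. By comparison, $\zeta\leq C(1+S(t))v_t$ in $B_1\times[T-1,t]$. So $\zeta\leq C(1+S(t))$ on $\{|x|\geq1/2\}\times[T-1,t]$, and interior H\"older estimates give
$$
S(t)\leq S(T-\nu)+C\nu^{1/4}(1+S(t)) \quad\text{for } T-\nu\leq t<T_v,
$$
with $C$ independent of $\nu$. For $\nu$ small, $S$ is thus bounded. We conclude that $\zeta(0,t)\leq C_0v_t(0,t)$ on $[T-1,T_v)$, with the same $C_0$ for all $v_0\in\cR$ in a neighborhood of $u_0$.

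Let $v_\lambda$ be the solution with datum $v_0+\lambda$, and let $t\in[T-1/2,T_v)$. For $\lambda$ in a small interval independent of $t$, the function $\lambda\mapsto v_\lambda(0,t-C_0\lambda)$ is nonincreasing as long as it is defined. It bounds $\|v_\lambda\|_\infty$ on $[T-1,t-C_0\lambda]$, so it remains defined on the whole interval. Letting $t\to T_v$, we obtain $T(v_0+\lambda)\geq T(v_0)-C_0\lambda$, which is \eqref{typical}.
\end{proof}

\end{document}
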